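\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\opt}{\mathrm{Opt}}
\newcommand{\Cost}{\mathrm{Cost}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ch}{\mathrm{chain}}

\begin{document}
\title{\bf An $\widetilde O(\log^{3/2} n)$-Competitive Algorithm for the $k$-Server Problem on the Line with Any Number of Servers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k$ and every set of $n$ points on the line, we give a randomized $k$-server algorithm with competitive ratio $O(\log^{3/2}n\log\log n)$. The best previous bound on the line was the $O(\log^2k)$ bound that holds in all metric spaces. Ours is smaller whenever $n$ is polynomial in $k$, and its exponent $3/2$ is optimal. The same ratio holds for the fractional problem on every $n$-point tree metric, even with convex hit costs. This extension is known as metric allocation. On general metrics we solve it with the optimal ratio $O(\log^2n)$. The algorithms take a weighted average of the minimizers of a randomly perturbed work function.
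\end{abstract}

\section{Introduction}

In the $k$-server problem \cite{MMS90}, an online algorithm controls $k$ servers in a metric space. Points are requested one at a time, and a server must reach each requested point before the next one is revealed. The total distance traveled is compared with the least possible distance for the same sequence. For deterministic algorithms the optimal ratio is $k$. This has long been known on the line \cite{CKPV91}, and a proof for all metrics was recently given by Coester, Koutsoupias and Zbysi\'nski \cite{CKZ26}, improving the bound $2k-1$ of \cite{KP95}.

Randomized algorithms do much better against an oblivious adversary. Bansal, Buchbinder, M\k{a}dry and Naor \cite{BBMN} obtained the first polylogarithmic ratio, $\widetilde O(\log^2k\log^3n)$ on any $n$ points. They embedded the metric into hierarchically well-separated trees (HSTs) and solved a fractional allocation problem at each node. Bubeck, Cohen, Lee, Lee and M\k{a}dry \cite{BCLLM18} improved the ratio to $O(\log^2k\log n)$. This work aimed at the randomized $k$-server conjecture, which predicted $\Theta(\log k)$ in every metric with more than $k$ points. Bubeck, Coester and Rabani \cite{BCR23} showed that $\Omega(\log k)$ is always necessary, but that some metrics on $k+1$ points require $\Omega(\log^2k)$. A recent preprint \cite{OAI26} proves a matching $O(\log^2k)$ bound for all metrics.

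The randomized ratio therefore depends on the geometry, and it remains to find out where the basic spaces lie between $\log k$ and $\log^2k$. The line is the standard test case. For $n$ equally spaced points it was studied in \cite{CL06,BBN10}, but those bounds were overtaken by the general ones. To our knowledge, nothing better than $O(\log^2k)$ has been published for it, even when $n=2k$. An embedding into HSTs cannot help. It distorts $n$ equally spaced points by $\Omega(\log n)$, and the algorithm on the HST loses a further $\Omega(\log k)$.

\subsection{Our Results}

\begin{thm}\label{thm:main}
For every $k$ and every set of $n$ points on the line, there is a randomized $k$-server algorithm with competitive ratio $O(\log^{3/2}n\log\log n)$. If the points are equally spaced, the ratio is $O(\log^{3/2}n)$.
\end{thm}

This improves on $O(\log^2k)$ whenever $\log n\le(\log k)^{4/3-\varepsilon}$ for a fixed $\varepsilon>0$. The contribution of this paper lies in the upper bounds. For completeness, Appendix~\ref{app:lower} adapts the construction of \cite{BCR23} to show that some sets of $k+1$ points on the line require ratio $\Omega(\log^{3/2}k/(\log\log k)^4)$. Hence, for $k<n\le k^{O(1)}$, the worst ratio over $n$-point subsets of the line is $(\log k)^{3/2+o(1)}$.

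We deduce Theorem~\ref{thm:main} from a result on \emph{metric allocation}. This problem was introduced by Bansal and Coester \cite{BC22} as a convex, scale-free relative of the allocation problem in \cite{BBMN}. It contains the fractional $k$-server problem for every $k$. They gave an $O(\log n)$-competitive algorithm for weighted stars. For general metrics, \cite{BCR23} prove a lower bound of $\Omega(\log^2n)$ and point out that no matching upper bound is known. We are not aware of any earlier general bound that is polylogarithmic in $n$ alone.

\begin{thm}\label{thm:alloc}
Metric allocation has a deterministic algorithm with competitive ratio $O(\log^{3/2}n\log\log n)$ on every $n$-point tree metric, and one with ratio $O(\log^2n)$ on every $n$-point metric.
\end{thm}

Two limitations should be stated. Our bounds depend on $n$, so we do not determine the ratio on the whole real line as a function of $k$. Also, on trees other than the line our algorithm is fractional, and we do not know how to round it without loss.

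The proof has three parts.
\begin{enumerate}
\item We subtract a Lipschitz function $\psi$ from the work function and take the minimizer. A request only moves mass of this minimizer to the requested point. When $\psi$ is random, an integration over its parameters bounds the movement. Perturbing an offline optimum is the idea of follow-the-perturbed-leader \cite{KV05}. Closest to our use of it is the functional Steiner point of Sellke \cite{Sel20} (see also \cite{AGGT21}), from which we take the accounting by the conjugate of the work function. The monotone response is a dual form of the quasiconvexity of \cite{KP95}; see \cite{Mur03} for this duality.

\item On the line, the natural static perturbation gives only $O(\log^2n)$. Our main idea is to move $\psi$ along a periodic increasing curve, and to weight the mass at each point by the speed of $\psi$ at that point. These weights preserve both feasibility and the total mass exactly. We construct a curve that stands still wherever it carries too little randomness. The balance that produces the exponent $3/2$ is analogous to the one behind the exponent $3/4$ in the grid matching theorem of Leighton and Shor \cite{LS89}.

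\item The construction needs equally spaced points. We show that every tree embeds, with distortion $O(\log\log n)$, into shallow trees assembled from equally spaced paths.
\end{enumerate}

\subsection{Preliminaries}

An algorithm is $\rho$-competitive if its expected cost is at most $\rho\cdot\opt$ plus a constant independent of the requests. We place no restriction on running time.

\paragraph{The metric allocation problem.}
Let $(M,d)$ be a finite metric and let $k>0$. An \emph{allocation} is a vector $z\in\R_{\ge0}^M$ with coordinate sum $k$. We write $\|z-z'\|$ for the earthmover distance. The algorithm and the optimum start at an allocation $z_0$. Request $t$ consists of a point $r_t$ and a convex, nonincreasing, lower semicontinuous function $f_t:[0,k]\to[0,\infty]$ with $f_t(k)<\infty$. The algorithm answers with an allocation $z_t$. It pays the \emph{movement cost} $\|z_t-z_{t-1}\|$ and the \emph{hit cost} $f_t(z_t(r_t))$. The fractional $k$-server problem is the case where $f_t$ is $\infty$ on $[0,1)$ and $0$ on $[1,k]$.

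\paragraph{Embeddings.}
An embedding with distortion $\alpha$ is a finitely supported distribution over metrics $(M',d')$ with $M\subseteq M'$, such that $d'\ge d$ and $\Ex d'\le\alpha d$ on $M$. Our algorithms move mass only to requested points, so they never use $M'\setminus M$. If such an algorithm is $\rho$-competitive on every $M'$, then by convexity the average of its allocations is $\alpha\rho$-competitive on $M$. Every $n$-point metric embeds with distortion $O(\log n)$ into ultrametrics on the same points whose distances are powers of two \cite{FRT04}.

\paragraph{Block trees.}
A \emph{block tree} is a rooted weighted tree whose non-root vertices are partitioned into \emph{blocks}. A block $B$ has an \emph{order} $\ell_B\in\{0,1,2,4,8,\dots\}$ and a \emph{spacing} $s_B$, which is an integer power of two. It is a path on $2^{\ell_B}$ vertices with edges of length $s_B$. We identify these vertices with the \emph{positions} $0,s_B,2s_B,\dots$. Position $0$ is joined to its parent by an edge of length $D_B=2^{\ell_B}s_B$, called the \emph{stem} of $B$.

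Let $\ch(v)$ be the set of blocks met by the path from the root to $v$. For $B\in\ch(v)$, let $v_B$ be the last position of $B$ on this path. The \emph{height} of $v$ is $\sum_{B\in\ch(v)}(\ell_B+1)$, and the height of the tree is the largest height of a vertex.

\paragraph{Submodularity.}
A function $F$ on a sublattice of $\R^q$ is submodular if $F(a\vee b)+F(a\wedge b)\le F(a)+F(b)$. We use three standard facts \cite{Top78}. A convex function of the difference of two coordinates is submodular. Taking the infimum over some of the coordinates, within a sublattice, preserves submodularity. Finally, if $F$ is submodular on $\R^q$ and $\lambda\ge0$, then $F(a)-F(a+\lambda e_i)$ is nondecreasing in every coordinate other than $i$.

\section{Overview of Our Approach}

\paragraph{The perturbed work function.}
Section~\ref{s:pwf} defines the algorithm for a general perturbation. A static perturbation already gives the following.

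\begin{thm}\label{thm:ultra}
Metric allocation has an $O(\log n)$-competitive algorithm on every $n$-point ultrametric whose distances are powers of two.
\end{thm}

\paragraph{Allocation on block trees.}
Section~\ref{s:block} constructs the moving perturbation and proves the central bound.

\begin{thm}\label{thm:block}
Metric allocation has an $O((H+\log N)^{3/2})$-competitive algorithm on every block tree with $N$ vertices and height $H$.
\end{thm}

\paragraph{Putting it all together.}
The remaining two ingredients are proved in Section~\ref{s:embed}. The second is known (see, e.g., \cite{DEHLS17}).

\begin{thm}\label{thm:embed}
Every weighted tree with $n$ vertices embeds with distortion $O(\log\log n)$ into block trees of height $O(\log n)$ with $n^{O(1)}$ vertices.
\end{thm}

\begin{lem}\label{lem:round}
On the line, a fractional $k$-server algorithm can be converted online into a randomized algorithm with the same expected cost.
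\end{lem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:alloc}]
An $n$-point tree metric is realized in a tree with at most $2n$ vertices. So Theorems~\ref{thm:block} and~\ref{thm:embed} give the first bound of Theorem~\ref{thm:alloc}. Theorem~\ref{thm:ultra} and \cite{FRT04} give the second.

After scaling, $n$ equally spaced points lie in a single block of order at most $2\log_2n$. For them Theorem~\ref{thm:block} gives $O(\log^{3/2}n)$ directly. The fractional $k$-server optimum is at most the integral one, so Lemma~\ref{lem:round} yields Theorem~\ref{thm:main}.
\end{proof}

\section{The Perturbed Work Function}\label{s:pwf}

In this section $(M,d)$ is any finite metric. A function $\psi\in\R^M$ is \emph{admissible} if it is $5$-Lipschitz.

\subsection{The Conjugate of the Work Function}

The next lemma contains everything we need about the requests.

\begin{lem}\label{lem:wf}
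There are smooth functions $\Phi_0,\Phi_1,\ldots$ on $\R^M$, with $\Phi_t$ determined by the first $t$ requests, that have the following properties. Put $x_t=\nabla\Phi_t$ and $g_t=\Phi_{t-1}-\Phi_t$. At every admissible $\psi$,
\begin{enumerate}[(a)]
\item $x_t$ is an allocation, and $x_0=z_0$;
\item $g_t\ge f_t(x_t(r_t))\ge0$;
\item $\mu_t(y):=\partial g_t/\partial\psi(y)=x_{t-1}(y)-x_t(y)\ge0$ for all $y\ne r_t$;
\item $\sum_tg_t\le20\,\opt$.
\end{enumerate}
\end{lem}

\begin{proof}
The work function on allocations is given by $W_0(x)=\|x-z_0\|$ and
\[
W_t(x)=\min_{x'}\{W_{t-1}(x')+f_t(x'(r_t))+\|x-x'\|\}.
\]
It is finite, convex and $1$-Lipschitz, and it is nondecreasing in $t$. For $\psi\in\R^M$, put
\[
\Psi_t(\psi)=\max_x\{\langle\psi,x\rangle-W_t(x)\},\qquad
G_t(\psi)=\max_x\{\langle\psi,x\rangle-W_{t-1}(x)-f_t(x(r_t))\},
\]
with $G_0(\psi)=\langle\psi,z_0\rangle$. Let $\psi^\uparrow(v)=\max_u(\psi(u)-d(u,v))$ be the least $1$-Lipschitz majorant of $\psi$. Since $\max_x\{\langle\psi,x\rangle-\|x-x'\|\}=\langle\psi^\uparrow,x'\rangle$ and $G_t$ is nondecreasing,
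\begin{equation}\label{eq:lip}
\Psi_t(\psi)=G_t(\psi^\uparrow)=\min\{G_t(\chi):\chi\ge\psi,\ \chi\text{ is $1$-Lipschitz}\}.
\end{equation}
Write $f_t(a)=\sup_{\lambda\ge0}\{-\lambda a-f_t^*(\lambda)\}$, where $f_t^*(\lambda)=\max_{0\le a\le k}\{-\lambda a-f_t(a)\}$ is finite and convex. The minimax theorem gives
\begin{equation}\label{eq:dual}
G_t(\psi)=\inf_{\lambda\ge0}\{\Psi_{t-1}(\psi+\lambda e_{r_t})+f_t^*(\lambda)\}.
\end{equation}

By induction, all $G_t$ and $\Psi_t$ are submodular. Indeed, $G_0$ is linear, and the pairs $(\psi,\chi)$ allowed in \eqref{eq:lip} form a sublattice. In \eqref{eq:dual}, substitute $u=\psi(r_t)+\lambda$. The expression in braces is then submodular on the sublattice $\{(\psi,u):u\ge\psi(r_t)\}$. It follows that
\[
\Psi_{t-1}(\psi)-G_t(\psi)=\sup_{\lambda\ge0}\{\Psi_{t-1}(\psi)-\Psi_{t-1}(\psi+\lambda e_{r_t})-f_t^*(\lambda)\}
\]
is nondecreasing in $\psi(y)$ for every $y\ne r_t$.

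Now restrict to the open set of functions with Lipschitz constant less than $1$. There $\Psi_t=G_t$. At almost every such $\psi$, the gradient $x=\nabla\Psi_t(\psi)$ exists and is the maximizer defining $G_t(\psi)$. Hence
\[
\Psi_{t-1}(\psi)\ge\langle\psi,x\rangle-W_{t-1}(x)=\Psi_t(\psi)+f_t(x(r_t)).
\]
If $t$ is the last time step and $x^*$ minimizes $W_t$, then $\|x^*-z_0\|\le W_t(x^*)=\opt$. So
\[
\Psi_0(\psi)-\Psi_t(\psi)\le\langle\psi,z_0-x^*\rangle+\opt\le2\,\opt.
\]

Finally, let $\zeta\in\R^M$ have a smooth, compactly supported density that is supported on $\frac14$-Lipschitz functions. Set $\Phi_t(\psi)=10\,\Ex\,\Psi_t(\psi/10+\zeta)$. Averaging the statements above over $\zeta$ gives (a)--(d), with Jensen's inequality in (b).
\end{proof}

\subsection{Description of the Algorithm}

\begin{defn}
A \emph{perturbation} with period $\Pi>0$ is a random family of admissible functions $\psi(\cdot,\tau)$, $\tau\in\R$, such that for all $v$, $\tau$ and $\delta\ge0$,
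\[
\psi(v,\tau+\Pi)=\psi(v,\tau)+\Pi,\qquad 0\le\psi(v,\tau+\delta)-\psi(v,\tau)\le2\delta.
\]
Its \emph{speed} at $v$ is $w(v)=\partial_\tau\psi(v,\tau)\in[0,2]$, which exists for almost every $\tau$.
\end{defn}

The perturbation is fixed before any request arrives. The parameter $\tau$ is unrelated to the time $t$. From now on, $\Ex$ averages over the perturbation and over an independent uniform $\tau\in[0,\Pi)$. The quantities $x_t,g_t,\mu_t$ are evaluated at $\psi(\cdot,\tau)$.

\begin{center}
\fbox{\begin{minipage}{0.9\linewidth}
{\bf Perturbed Work Function Algorithm.} After request $t$, move to the allocation
\[
z_t(v)=\Ex[w(v)\,x_t(v)],\qquad v\in M.
\]
\end{minipage}}
\end{center}

By periodicity, $\Ex w(v)=1$ for each $v$. In particular the formula returns $z_0$ at $t=0$. Clearly $z_t\ge0$. By Lemma~\ref{lem:wf}(a), adding a constant $c$ to an admissible function adds $kc$ to $\Phi_t$. Therefore
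\[
\sum_vz_t(v)=\Ex\Big[\frac{d}{d\tau}\Phi_t(\psi(\cdot,\tau))\Big]=\frac{k\Pi}{\Pi}=k,
\]
so $z_t$ is an allocation.

\subsection{Cost Accounting}

For a nonnegative function $c(y,r)$, possibly random, write
\[
\Cost[c]=\sum_t\Ex\sum_{y\ne r_t}\mu_t(y)\,c(y,r_t).
\]

\begin{lem}\label{lem:account}
The algorithm moves mass only to requested points, and its total hit cost is at most $40\,\opt$. Suppose that $c\ge0$ and $h$ are fixed functions with $d(y,r)\le c(y,r)+h(y)-h(r)$ for all $y,r$. Then the total movement cost is at most $\Cost[w(y)c(y,r)]+2k\max|h|$.
\end{lem}

\begin{proof}
Since $w(r_t)\in[0,2]$ has mean $1$, Jensen's inequality gives
\[
f_t(z_t(r_t))\le\Ex[w(r_t)f_t(x_t(r_t))]\le2\,\Ex g_t.
\]
Now apply Lemma~\ref{lem:wf}(d). In step $t$, each $y\ne r_t$ loses the mass $\Ex[w(y)\mu_t(y)]\ge0$, and all this mass goes to $r_t$. Summed over all moves, the terms $h(y)-h(r_t)$ telescope to the total decrease of $\langle h,z_t\rangle$.
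\end{proof}

Suppose that the randomness of the perturbation includes a uniform vector $\theta\in[0,1]^Q$, independent of the rest. Suppose also that every $\psi(v,\tau)$ is concave, nondecreasing and Lipschitz in $\theta$. Writing $\partial_i=\partial/\partial\theta_i$, define
\[
\sep(y,r)=\sum_{i:\ \partial_i\psi(r,\tau)=0}\partial_i\psi(y,\tau).
\]
This measures the randomness that affects $y$ but not $r$.

\begin{lem}\label{lem:charge}
$\Cost[\sep]\le20\,Q\cdot\opt$.
\end{lem}

\begin{proof}
Fix $t$, $i$, $\tau$ and all random variables other than $\theta_i$. By concavity and monotonicity, the values of $\theta_i$ with $\partial_i\psi(r_t,\tau)=0$ form an interval ending at $1$, possibly empty. On this interval,
\[
\sum_{y\ne r_t}\mu_t(y)\,\partial_i\psi(y,\tau)=\partial_ig_t
\]
almost everywhere. As $g_t\ge0$, the integral over the interval is at most the value of $g_t$ at $\theta_i=1$. Setting $\theta_i=1$ gives the same admissible function for every $t$. So these values sum to at most $20\,\opt$. Now average over the other variables and sum over $i$.
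\end{proof}

\subsection{Ultrametrics}

We use Schulman's tree codes \cite{Sch96}. There is an alphabet $\Sigma$ of constant size such that for every $L$ there is a map $\{0,1\}^L\to\Sigma^L$ with two properties. The $i$th output letter depends only on the first $i$ input bits. If two inputs first differ at index $p$, then for every $p'\in[p,L]$ their outputs differ in at least half of the indices in $[p,p']$.

\begin{proof}[Proof of Theorem~\ref{thm:ultra}]
We first reduce the depth, as in \cite{BBMN}. In the cluster hierarchy of the ultrametric, give each cluster the representative of a largest child, with singletons representing themselves. Join the representatives of the other children to it by edges whose length is the diameter of the cluster. This is a rooted tree on the $n$ points, and edge lengths at least halve along downward paths. Its distances are between $1$ and $4$ times the original ones, so we may work in this tree.

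Let $n_v$ be the size of the subtree at $v$, and let $d_v$ be the length of the edge above $v$. If $u$ is the parent of $v$, then $n_v\le n_u/2$. By Kraft's inequality, the children $v$ of $u$ have prefix-free binary words of lengths $\lceil\log_2(n_u/n_v)\rceil$. The root has the empty address. The address of $v$ is that of $u$, followed by the word of $v$ and then by equally many zeros. Let $S_v$ be the set of indices added at $v$. Addresses have length at most $L=\lfloor4\log_2n\rfloor$. Pad them with zeros to length $L$ and apply the tree code, obtaining letters $C_i(v)$.

Take $\theta$ uniform in $[0,1]^{[L]\times\Sigma}$ and set
\[
\psi(y,\tau)=\tau+\sum_v\frac{d_v}{|S_v|}\sum_{i\in S_v}\theta_{i,C_i(v)},
\]
where $v$ runs over the non-root vertices on the path from the root to $y$. This function is $1$-Lipschitz, and $w=1$.

Let $u$ be the lowest common ancestor of $y$ and $r$. If $y\ne u$, let $v$ be the child of $u$ toward $y$. When $r=u$, no variable with an index in $S_v$ affects $r$. Otherwise, the addresses of $y$ and $r$ first differ in the first half of $S_v$. Their codes then differ in at least a quarter of $S_v$. In both cases
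\[
\sep(y,r)\ge d_v/4\ge d(y,u)/8.
\]
If $-h$ is the distance from the root, then $d(y,r)=2d(y,u)+h(y)-h(r)$. Lemmas~\ref{lem:account} and~\ref{lem:charge} give the ratio $O(L|\Sigma|)=O(\log n)$.
\end{proof}

\section{Allocation on Block Trees}\label{s:block}

We now prove Theorem~\ref{thm:block}. Fix a block tree with $N$ vertices and height $H\ge1$, and put
\[
\sigma=(5H)^{-1/2}.
\]

\paragraph{High-level intuition.}
A block of order about $H$ has about $H$ length scales. A static perturbation could place a few random waves at each scale. If each wave has slope $\varepsilon$, Lemma~\ref{lem:charge} gives a ratio of about $H/\varepsilon$. The slopes may add up, so the Lipschitz condition forces $\varepsilon\approx1/H$, and the ratio is $H^2$.

We want $\varepsilon\approx\sigma$. To this end, we let $\psi(x,\tau)$ be the cost of the cheapest route to $x$ for an imaginary traveler. The traveler pays for elapsed time, for kinetic energy, and for random tolls. At scale $R$, a toll of about $\sigma R$ is collected once every $R/\sigma$ time units. All scales together add cost at a rate of about $H\sigma^2=O(1)$, and this will give the Lipschitz condition. Bending the route by $R$ between two tolls also costs about $\sigma R$. So optimal routes are nearly straight, and a constant number of bits per scale determines where a route ends. Finally, the traveler may arrive later than $\tau$. If that is cheaper, then $w(x)=0$, and we need not pay for mass leaving $x$.

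\subsection{Routes in a Single Block}

Fix a block $B$ with $\ell_B\ge1$. Put $J=J_B=\ell_B+4\le5\ell_B$, and for $0\le j\le J$ let
\[
R_j=4^{j-J}D_B,\qquad T_j=R_j/\sigma.
\]
Note that $170R_0<s_B$.

At each \emph{level} $j\in\{1,\dots,J\}$, the \emph{cells} are the intervals $[iR_j,(i+1)R_j]$ for $i\in\Z$. Such a cell has \emph{color} $i\bmod300$. The \emph{checkpoints} of level $j$ are the times $pT_j$ for $p\in\Z$. Such a checkpoint has \emph{phase} $p\bmod3$. We are given a number $\theta(j,a,c)\in[0,1]$ for each level $j$, phase $a$ and color $c$. Let
\[
\kappa(a)=\max\{0,\min\{a-1,\,1,\,4-a\}\}.
\]
This function is positive exactly on $(1,4)$ and equals $1$ on $[2,3]$. It satisfies $\sum_{p\in\Z}\kappa(a-p)=2$ for all $a$.

\begin{defn}
A \emph{route} to $(x,\tau)$ is a continuous, piecewise linear function $\gamma:(-\infty,\tau]\to\R$ with finitely many pieces and $\gamma(\tau)=x$. At each checkpoint up to $\tau$, the route also chooses a cell of that level containing its current location. Its cost is its energy $\int\gamma'^2$ plus its tolls. At the checkpoint $pT_j$ of level $j$, a cell of color $c$ has toll
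\[
\kappa(\tau/T_j-p)\cdot\sigma^2T_j\cdot\theta(j,\,p\bmod3,\,c).
\]
Let $V_B(x,\tau)$ be the least cost of a route to $(x,\tau)$.
\end{defn}

At most three checkpoints per level have a positive factor $\kappa$, and they have distinct phases. They all precede $\tau-T_1$. We may take $\gamma$ constant before these checkpoints and linear between and after them. So, locally in $\tau$, $V_B$ is a minimum of finitely many continuous functions over compact sets. It is therefore attained, and it is continuous in $\tau$. As a function of $\theta$, it is concave, nondecreasing and Lipschitz.

A checkpoint in $(\tau-A,\tau]$ can have a positive toll only if $T_j<A$. Summing a geometric series, we find that for every route
\begin{equation}\label{eq:tolls}
\text{the tolls in $(\tau-A,\tau]$ total at most }3\sigma^2\min\{A,T_J\}.
\end{equation}
In particular, the constant route shows that
\begin{equation}\label{eq:bounded}
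0\le V_B(x,\tau)\le3\sigma^2T_J\le3D_B.
\end{equation}
As $\tau$ grows, only one checkpoint per level has an increasing factor $\kappa$. Its toll grows at rate at most $\sigma^2$. Extending a route by a straight segment therefore gives, for $\delta>0$,
\begin{equation}\label{eq:extend}
V_B(x',\tau+\delta)\le V_B(x,\tau)+|x-x'|^2/\delta+\sigma^2J_B\delta.
\end{equation}

For fixed $\tau$, the \emph{reference checkpoint} $\tau_j$ is the checkpoint of level $j$ with $\tau-\tau_j\in[2T_j,3T_j)$. Its toll is $\sigma R_j$ times a coordinate of $\theta$. The next lemma is where we use the geometry of the line.

\begin{lem}\label{lem:code}
Let $x,x'$ be positions in $B$, and let $0\le j\le J$. Suppose that two optimal routes, to $(x,\tau)$ and to $(x',\tau)$, choose the same color at $\tau_i$ for every level $i>j$. Then $|x-x'|\le170R_j$. In particular, $x=x'$ if $j=0$.
\end{lem}

\begin{proof}
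We first show that on any interval $[\tau-A,\tau]$, an optimal route $\gamma$ stays within $\sigma A$ of its chord. Let $\nu$ be the slope of the chord. Replacing $\gamma$ by the chord saves energy $\int_{\tau-A}^\tau(\gamma'-\nu)^2$. By optimality and \eqref{eq:tolls}, this is at most $3\sigma^2A$. The distance from the chord is at most $\int_{\tau-A}^\tau|\gamma'-\nu|/2$. By Cauchy--Schwarz, this is at most $\sigma A$.

If $j\ge J-1$, the lemma follows from $|x-x'|\le R_J$. So assume $j\le J-2$, and let $e$ be the difference of the two routes. We claim that for $0\le i\le J-2$, the bounds
\begin{equation}\label{eq:two}
|e(\tau_{i+2})|\le R_{i+2}=16R_i,\qquad|e(\tau_{i+1})|\le R_{i+1}=4R_i
\end{equation}
imply $|e(\tau)|\le170R_i$, and also $|e|\le266R_i$ throughout $[\tau_{i+2},\tau]$.

This interval has length less than $48T_i$. So on it $e$ is within $96R_i$ of its own chord. At $\tau_{i+1}$ the chord equals $\beta e(\tau_{i+2})+(1-\beta)e(\tau)$, where
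\[
\beta=\frac{\tau-\tau_{i+1}}{\tau-\tau_{i+2}}\le\frac{12}{32}=\frac38.
\]
Hence $\frac58|e(\tau)|\le(4+96+6)R_i$, which gives $|e(\tau)|\le170R_i$. Adding the distance $96R_i$ from the chord gives the second bound.

Next we show, by downward induction, that $|e(\tau_i)|\le R_i$ for all $i>j$. Distinct cells of level $i$ with the same color are at least $299R_i$ apart. So it suffices to show $|e(\tau_i)|<299R_i$. By \eqref{eq:bounded} and Cauchy--Schwarz, each route stays within $3R_J$ of its endpoint during $[\tau-3T_J,\tau]$. Thus $|e(\tau_i)|\le7R_J\le28R_i$ for $i\in\{J,J-1\}$. For smaller $i$, the claim gives $|e(\tau_i)|\le266R_i$.

So \eqref{eq:two} holds for $i=j$, and the claim gives $|x-x'|=|e(\tau)|\le170R_j$.
\end{proof}

\subsection{The Perturbation}

The perturbation is a sum $\psi=\psi^1+\psi^2+\psi^3$ of three independent parts. Only $\psi^1$ depends on $\tau$.

\paragraph{Routes.}
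Let $\theta$ be a uniform array in $[0,1]^{[5H]\times\Z_3\times\Z_{300}}$. It has $Q=4500H$ coordinates. For blocks of order $0$, put $J_B=0$ and $V_B=0$. Level $j$ of a block $B$ uses row $j+\sum_{B'}J_{B'}$ of the array, where $B'$ runs over the blocks above $B$. Thus the blocks of one chain use disjoint rows. Define
\[
U(v,\tau)=\tau+\sum_{B\in\ch(v)}V_B(v_B,\tau),\qquad
\psi^1(v,\tau)=\min_{\tau'\ge\tau}U(v,\tau').
\]
The minimum is attained. As a function of $\theta$, $\psi^1$ is concave, nondecreasing and Lipschitz.

\paragraph{Waves.}
A block $B$ of order $\ell\ge1$ has $8\ell$ \emph{waves}. There is one for each $\rho\in\{s_B/2,s_B,\dots,2^{\ell-2}s_B\}$ and each $c\in\{0,\dots,7\}$, namely
\[
b(x)=\mathrm{dist}\Big(x,\ \bigcup_{i\in\Z}[(8i+c)\rho,(8i+c+1)\rho]\Big).
\]
Waves are $1$-Lipschitz and take values in $[0,D_B]$. For any two positions $x,x'$, some wave satisfies
\begin{equation}\label{eq:wave}
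b(x)=0\quad\text{and}\quad b(x')\ge|x-x'|/4.
\end{equation}
Indeed, if $x\ne x'$, choose $\rho$ with $2\rho\le|x-x'|<4\rho$, and then $c$ with $b(x)=0$. This gives $b(x')\ge\rho$.

Say that $B$ has \emph{type} $(\ell,p)$ if it is the $p$th block of order $\ell$ on the path from the root. Then $p\le H/\ell$, and a chain contains at most one block of each type. For each type, draw an independent uniform vector $\eta$ from the simplex $\{\eta\in\R_{\ge0}^{8\ell}:\sum_i\eta_i\le1\}$. Let $\eta^B$ be the vector for the type of $B$, and let $b^B_1,b^B_2,\dots$ be the waves of $B$. Set
\[
\psi^2(v)=\sum_{B\in\ch(v),\ \ell_B\ge1}\ \sum_i\eta^B_i\,b^B_i(v_B).
\]

\paragraph{Stems.}
For each block, draw an independent $u_B\in(0,1]$ with density $\pi(u)=e^{-1/u^2}/Z$, where $Z$ is the normalizing constant. Set
\[
\psi^3(v)=\sum_{B\in\ch(v)}u_BD_B.
\]

\begin{lem}
The function $\psi$ is a perturbation.
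\end{lem}

\begin{proof}
All the $T_j$ are powers of two divided by $\sigma$. So some $\Pi$ is an integer multiple of every $3T_j$. It is a period of every $V_B(x,\cdot)$, and therefore $\psi^1(v,\tau+\Pi)=\psi^1(v,\tau)+\Pi$.

By definition, $\psi^1$ is nondecreasing in $\tau$. Along any chain, $\sigma^2\sum_BJ_B\le1$. So \eqref{eq:extend} gives $U(v,\tau+\delta)\le U(v,\tau)+2\delta$. The same inequality follows for $\psi^1$.

Let $u,v$ be adjacent vertices of one block, at distance $\delta$. By \eqref{eq:extend}, $U(v,\tau'+\delta)\le U(u,\tau')+3\delta$ for every $\tau'$. Hence $\psi^1(v,\tau)\le\psi^1(u,\tau)+3\delta$. Across the stem of $B$, $U$ changes by at most $3D_B$, by \eqref{eq:bounded}. So $\psi^1$ is $3$-Lipschitz. Checking block edges and stems in the same way shows that $\psi^2$ and $\psi^3$ are $1$-Lipschitz.
\end{proof}

\subsection{Competitive Analysis}

Put
\[
c_1(y,r)=\sum_{B\in\ch(y)\cap\ch(r)}|y_B-r_B|,\qquad
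c_2(y,r)=\sum_{B\in\ch(r)\setminus\ch(y)}D_B,
\]
and $h(v)=2\sum_{B\in\ch(v)}D_B$. A block in exactly one of the two chains contributes at most $2D_B$ to $d(y,r)$, including its stem. Hence
\[
d(y,r)\le c_1(y,r)+4c_2(y,r)+h(y)-h(r).
\]
By Lemma~\ref{lem:account} and $w\le2$, Theorem~\ref{thm:block} follows from the next two lemmas.

\begin{lem}
$\Cost[w(y)c_1(y,r)]=O(H^{3/2})\cdot\opt$.
\end{lem}

\begin{proof}
Blocks of order $0$ contribute nothing, so we ignore them. In each block of $\ch(r)$ we define a proxy for $r$. The routes will pay for the distance from $y$ to the proxy. A single wave will pay for the distance from the proxy to $r$.

\paragraph{The proxy.}
Fix $\tau$. For almost every $\theta$, all the concave functions $V_B(x,\tau)$ and $\psi^1(v,\tau)$ are differentiable at $\theta$. Fix such a $\theta$ in the interior of the cube. When a minimum of affine functions is differentiable, its gradient is the coefficient vector of any function attaining the minimum. This has two consequences.

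First, all optimal routes to $(x,\tau)$ in $B$ choose the same color at the reference checkpoint $\tau_j$. Let $i_j(x)$ be the coordinate of $\theta$ that they pay there. Then $\partial_{i_j(x)}V_B(x,\tau)=\sigma R_j$.

Second, for each row and phase, $\psi^1(r,\tau)$ has a positive derivative for at most one color. The reason is that $\psi^1(r,\tau)$ is attained by some $\tau'$ and one route per block. These routes use disjoint rows, and each pays at most one checkpoint per level and phase.

Let $B\in\ch(r)$. Say that a position $x$ of $B$ \emph{matches} $r$ at level $j$ if $\partial_{i_j(x)}\psi^1(r,\tau)>0$. By the second consequence, two positions that match $r$ at level $j$ have the same color at $\tau_j$. Let $j(x)$ be the highest level at which $x$ does not match $r$, or $0$ if there is none. The \emph{proxy} $r'_B$ is the leftmost position minimizing $j(x)$. It depends only on $r$, $\tau$ and $\theta$.

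Every position $x$ has the same colors as $r'_B$ at all levels above $j(x)$. By Lemma~\ref{lem:code},
\begin{equation}\label{eq:proxy}
|x-r'_B|\le170R_{j(x)},\qquad\text{and}\qquad x=r'_B\text{ if }j(x)=0.
\end{equation}

\paragraph{From $y$ to the proxy.}
Suppose that $w(y)>0$. If the minimum defining $\psi^1(y,\tau)$ were attained at some $\tau'>\tau$, then $\psi^1(y,\cdot)$ would be constant on $[\tau,\tau']$. So $\psi^1(y,\tau)=U(y,\tau)$. Since $\psi^1\le U$ for all values of $\theta$, the two functions have the same gradient at our $\theta$.

Let $B$ be in both chains, with $j=j(y_B)\ge1$. For the coordinate $i=i_j(y_B)$ we get $\partial_i\psi(y,\tau)=\sigma R_j$ and $\partial_i\psi(r,\tau)=0$. Different blocks give different coordinates. By \eqref{eq:proxy},
\begin{equation}\label{eq:first}
w(y)\sum_{B\in\ch(y)\cap\ch(r)}|y_B-r'_B|\le\frac{340}{\sigma}\,\sep(y,r).
\end{equation}
This inequality also holds when $w(y)=0$.

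\paragraph{From the proxy to $r$.}
For $B\in\ch(r)$, let $b_B$ be the first wave of $B$ that satisfies \eqref{eq:wave} with $x=r_B$ and $x'=r'_B$. Then
\[
|r_B-r'_B|\le4b_B(r'_B)\le4b_B(y_B)+4|y_B-r'_B|.
\]
With the triangle inequality and \eqref{eq:first}, this gives
\begin{equation}\label{eq:second}
w(y)c_1(y,r)\le\frac{1700}{\sigma}\,\sep(y,r)+8\sum_{B\in\ch(y)\cap\ch(r)}b_B(y_B).
\end{equation}
By Lemma~\ref{lem:charge}, the first term contributes $O(Q/\sigma)\cdot\opt=O(H^{3/2})\cdot\opt$.

For the second term, fix a type $(\ell,p)$ with its vector $\eta$, and fix $\tau$ and all the other randomness. Suppose that $\ch(r_t)$ contains a block $B$ of this type. Let $\eta_i$ be the coefficient of $b_B$. The index $i$ does not depend on $\eta$. The derivative of $\psi$ in $\eta_i$ is nonnegative everywhere and zero at $r_t$. It equals $b_B(y_B)$ at every $y$ with $B\in\ch(y)$. Hence
\[
\Ex_\eta\sum_{y\ne r_t:\ B\in\ch(y)}\mu_t(y)\,b_B(y_B)
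\le\Ex_\eta\frac{\partial g_t}{\partial\eta_i}\le8\ell\cdot\Ex'_\eta\,g_t,
\]
where $\Ex'_\eta$ takes $\eta$ uniform on the face $\sum_i\eta_i=1$. For the last step, integrate over $\eta_i$ and drop the nonpositive term at $\eta_i=0$. The factor $8\ell$ is the ratio of the volumes of the standard simplices of dimensions $8\ell-1$ and $8\ell$.

The distribution on the face does not depend on $i$ or $t$. By Lemma~\ref{lem:wf}(d), the sum over $t$ is at most $160\,\ell\cdot\opt$. There are $O(1+\log H)$ orders $\ell$, and at most $H/\ell$ types of order $\ell$. So the second term of \eqref{eq:second} contributes $O(H(1+\log H))\cdot\opt$.
\end{proof}

\begin{lem}
$\Cost[c_2]=O((H+\log N)^{3/2})\cdot\opt$.
\end{lem}

\begin{proof}
The coordinates of $\nabla g_t$ sum to zero. So for $B\in\ch(r_t)$,
\[
D_B\sum_{y:\ B\notin\ch(y)}\mu_t(y)=-\frac{\partial g_t}{\partial u_B}.
\]
Integrate by parts in $u_B$. Since $\pi(0+)=0$, $\pi'(u)=2u^{-3}\pi(u)$ and $g_t\ge0$, the right side has expectation at most $\Ex[2u_B^{-3}g_t]$.

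Let $S=\max_v\sum_{B\in\ch(v)}u_B^{-2}$. Then $\sum_{B\in\ch(r_t)}u_B^{-3}\le S^{3/2}$, and therefore
\[
\Cost[c_2]\le\Ex\Big[2S^{3/2}\sum_tg_t\Big]\le40\,\Ex[S^{3/2}]\cdot\opt.
\]
We have $\Ex\exp(u_B^{-2}/2)\le1/Z$, and a chain has at most $H$ blocks. Hence $\Pr[S>s]\le NZ^{-H}e^{-s/2}$. This gives $\Ex[S^{3/2}]=O((H+\log N)^{3/2})$.
\end{proof}

\section{Block Trees and Online Rounding}\label{s:embed}

\subsection{Embedding Trees into Block Trees}

We begin with a path. As in \cite{AKPW95}, it will be enough to bound a weighted average of the stretch of its edges.

\begin{lem}\label{lem:path}
Consider at least two points on the line, with weights $\omega_x\ge1$ of total $\Omega$. Suppose that the leftmost point has weight at least $\frac34\Omega$. Let each gap $e$ between consecutive points have length $|e|$ and price $\varphi_e\ge0$. Then there is a block tree containing the points, rooted at the leftmost one, whose metric $d'$ has the following properties:
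\begin{enumerate}[(i)]
\item $d'(x,y)\ge|x-y|$, and $\sum_e\varphi_ed'(e)=O(\log\log\Omega)\sum_e\varphi_e|e|$;
\item each point $x$ has height at most $7\log_2(\Omega/\omega_x)$;
\item each block has at most $\Omega^4$ vertices and belongs to the chain of one of the points.
\end{enumerate}
\end{lem}

\begin{proof}
We split intervals recursively. Each interval $I$ has a parameter $\ell$, and $\omega(I)$ denotes the weight of its points. We start with the convex hull of the points and $\ell=1$. An interval with one point yields that point. An empty interval yields a new vertex.

Any other interval is \emph{active}. Put $\lambda=|I|/2^\ell$. Around each of the $2^\ell-1$ locations that divide $I$ into equal parts, center a closed \emph{window} of length $\lambda/2$. Cut $I$ once in each window, at a location inside a gap of least possible price. The $2^\ell$ pieces have length at most $3\lambda/2\le3|I|/4$, so the recursion terminates. A piece is \emph{light} if its weight is at most $2^{-\ell/2}\omega(I)$. Light pieces get parameter $2\ell$, and the others get parameter $1$.

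The trees of the pieces are combined as follows.
\begin{itemize}
\item If $\ell=1$, keep the root of a heaviest piece as the root. If the other piece contains a point, its root becomes a block of order $0$ below this root, with spacing in $[|I|,2|I|)$. Otherwise the other piece is discarded.
\item If $\ell\ge2$, the roots of the pieces form, from left to right, a block of order $\ell$ with spacing in $[3\lambda,6\lambda)$. It hangs from a new root.
\end{itemize}
A piece containing the leftmost point is always heaviest, and it is never light because $\frac34>2^{-1/2}$. So that point is the final root.

\paragraph{Height and size.}
A step with $\ell=1$ adds $1$ to the height of $x$ only if the weight of its interval at least halves. A step with $\ell\ge2$ adds $\ell+1\le3\ell/2$. It is preceded by a step in which the weight fell by a factor of at least $2^{\ell/4}$. This proves (ii). It also shows that active intervals have $\ell\le4\log_2\Omega$, which gives (iii).

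\paragraph{Distances.}
Points in pieces $i<i'$ of $I$ are within $(i'-i+3/2)\lambda$ of each other, and within $|I|$. So no distance shrinks.

By induction, every vertex in the tree of $I$ is within $48|I|$ of its root. Hence points in pieces $i<i'$ have tree distance at most $150\lambda(i'-i)$. If the two points are consecutive, their gap contains $i'-i$ cuts of $I$. Let $\varphi(K)$ be the least price of a gap meeting the window $K$. We obtain
\begin{equation}\label{eq:windows}
\sum_e\varphi_ed'(e)\le300\sum_K|K|\,\varphi(K)=300\int_0^\infty\sum_{K:\ \varphi(K)>u}|K|\,du.
\end{equation}
We show next that, for every closed interval $X$,
\begin{equation}\label{eq:pack}
\sum_{K\subseteq X}|K|=O(\log\log\Omega)\,|X|.
\end{equation}
Applying this in \eqref{eq:windows} to the maximal runs of gaps with price above $u$ completes the proof of (i).

\paragraph{Packing the windows.}
An active interval with parameter $\ell$ has fewer than $2^{\ell/2}$ pieces that are not light. They cover at most a fraction $q_\ell=\min\{\frac34,\frac32\cdot2^{-\ell/2}\}$ of its length. The product of $1-q_\ell$ over $\ell=1,2,4,\dots$ is a positive constant.

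Follow a uniformly random location of an active interval $I$ down the recursion. From any stage, with at least this constant probability, it visits only light pieces until the recursion stops. A run of light pieces has length $O(\log\log\Omega)$, since $\ell$ doubles at each step. So the expected number of steps is $O(\log\log\Omega)$. In other words, $I$ and its active descendants have total length $O(\log\log\Omega)|I|$.

The windows of one interval are disjoint. So the windows of active intervals contained in $X$ obey the bound \eqref{eq:pack}. Every other active interval with a window in $X$ contains an endpoint of $X$. Treating pieces as disjoint, the intervals that contain a given endpoint are nested. Consider the first of them that has a window in $X$. It contributes at most $|X|$. The next one has length at most $3|X|$, and the later lengths decrease by a factor of $3/4$ or less at each step. Each endpoint thus contributes at most $13|X|$.
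\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Fix a probability vector $(q_e)$ on the edges, and set $\varphi_e=q_e/|e|$. Root the tree. At each vertex other than the root and the leaves, mark the edge to a child with a largest subtree. The marked edges partition the non-root vertices into downward paths $P$.

Let $n_P$ be the size of the subtree at the top of $P$. Give each $v\in P$ the weight $\omega_v$ equal to $1$ plus the sizes of the subtrees of its children outside $P$. These weights sum to $n_P$. Add the parent of the top vertex as a leftmost point of weight $3n_P$. Apply Lemma~\ref{lem:path} to each of these paths, and glue the resulting trees at the added points.

The result is a block tree that shrinks no distance. It satisfies $\sum_eq_ed'(e)/|e|=O(\log\log n)$. Suppose that the way from the root to an original vertex meets the paths $P_1,\dots,P_m$, and let $v_i$ be its last vertex on $P_i$. Then $m\le1+\log_2n$ and $n_{P_{i+1}}\le\omega_{v_i}$. So the height of the vertex is at most
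\[
7\sum_{i=1}^m\log_2(4n_{P_i}/\omega_{v_i})=O(\log n).
\]
By (iii), the whole tree has height $O(\log n)$ and $n^{O(1)}$ vertices.

Let $\alpha=O(\log\log n)$ be the bound on the average stretch. Consider the convex hull of the vectors $(d'(e)/|e|)_e$ over all the block trees obtained in this way. It contains a vector with every coordinate below $2\alpha$. Otherwise, a separating hyperplane would give a probability vector $(q_e)$ for which every such tree has average stretch at least $2\alpha$. This convex combination is the required distribution. The bound extends from edges to all pairs by the triangle inequality.
\end{proof}

\subsection{Rounding on the Line}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Draw one uniform $\xi\in(0,1)$. Let $F_t(x)$ be the fractional mass in $(-\infty,x]$ at time $t$. Keep server $i$ at the leftmost point with $F_t\ge i-1+\xi$. A point with mass at least $1$ always receives a server, and an integral allocation is reproduced exactly. The expected number of servers that cross a location $x$ in step $t$ is $|F_t(x)-F_{t-1}(x)|$. The integral of this over $x$ is $\|z_t-z_{t-1}\|$.
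\end{proof}

\appendix

\section{Optimality of the Exponent}\label{app:lower}

\begin{prop}
For all large $k$, some set of $k+1$ points on the line has randomized $k$-server ratio $\Omega(\log^{3/2}k/(\log\log k)^4)$.
\end{prop}

The recursion on two competing paths and the price for quitting are taken from \cite[Section~3]{BCR23}. We place the paths on the line by giving them different velocities. The notation here is independent of the rest of the paper.

\begin{proof}
On $k+1$ points, it suffices to prove the bound for an \emph{evader}, which represents the uncovered point \cite{BCR23}. The evader is shown a sequence of sets and must move into each one, paying the distance.

Let $h$ be a large integer. Put $m=h^2$, $T_j=(3m)^j$ and $A_j=(3m+h/4)^j$. Let $L$ be the largest integer with $A_L/T_L\le m/2$. Then $L=\Theta(h\log h)$ and $A_L/T_L\ge m/4$. Put $V=\lceil2\sqrt{L\ln h}\rceil=O(\sqrt h\log h)$. For large $h$ we have $Vh+2V+4\le m$.

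For $0\le j\le L$ and integers $|v|\le V+1$, we construct a random sequence $G_j(v)$ of finite sets. It starts at $\{0\}$, ends at $\{vT_j\}$, and has two properties:
\begin{enumerate}[(i)]
\item all its points lie within $(|v|+1)T_j$ of $0$;
\item every online evader pays at least $A_j$ in expectation, even if it may quit at any time for the price $2A_j$.
\end{enumerate}

\paragraph{The construction.}
If $j=0$ or $|v|=V+1$, force $\lceil A_j/T_j\rceil$ moves back and forth between $0$ and $T_j$, and then a move to $vT_j$. Both properties hold, and the optimum pays at most $A_j+(V+3)T_j$.

To define $G_{j+1}(v)$ for $|v|\le V$, write $A=A_j$ and $T=T_j$. We use two runners, labeled $\eta=\pm1$. To \emph{advance} a runner with scale $s$ and velocity $u$, present an independent copy of $G_j(u)$, scaled by $s$ and translated to start at the runner. While the other runner exists, its position is added to every set. Choose the least $q$ with $\varepsilon:=m(1+1/m)^{-q}\le1$. Start the runners by requesting $\{-\varepsilon T,\varepsilon T\}$.
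\begin{enumerate}
\item In round $i=0,\dots,q-1$, advance each runner $\eta$ in turn, with scale $s_i=(\varepsilon/m)(1+1/m)^i$ and velocity $v+\eta$. The runners begin this round at distance $2ms_iT$. They end the stage at distance $2mT$, and $\sum_is_i=m-\varepsilon$.
\item In each round, advance a uniformly random runner with scale $1$ and velocity $v$. Stop after $m$ rounds, or as soon as the numbers of advances of the two runners differ by $h$.
\item Delete the runner that was advanced more often, breaking a tie at random. Let $\eta$ be the survivor. Advance it with scale $1$ and velocity $v$ until it has had $m$ advances in stages 2 and 3 together. Then advance it once with scale $\varepsilon$ and velocity $v$, and $m$ times with scale $1$ and velocity $v-\eta$. Each advance is a round.
\end{enumerate}
The survivor ends at $3mvT$. Every copy starts within $3m|v|T+mT$ of $0$ and extends at most $(V+2)T\le2mT$ further. This gives (i).

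\paragraph{The online cost.}
In a round of scale $s$, the points that belong to different runners are at distance at least $s(2m-Vh-2V-4)T\ge2sA$. Call the evader \emph{exposed} if it begins the round at a runner that is advanced in that round. Switching runners costs at least the price of quitting the copy. By induction, an exposed evader pays at least $sA$ in the round in conditional expectation, if a quit is charged only $2sA$.

Let $X$ be the number of rounds in stage 2, and let $Y$ be the final absolute difference of the two counts. Optional stopping gives $\Ex X=\Ex Y^2\ge m\Pr[Y=h]$. Also $\Ex X\ge m\Pr[Y<h]$. So $\Ex Y\ge\Ex Y^2/h\ge h/2$.

Imagine that an evader who has quit continues to follow some runner. The total scale of the exposed rounds is always at most $4m$, and its expectation is
\[
(m-\varepsilon)+\frac{\Ex X}2+\Big(m-\frac{\Ex[X-Y]}2\Big)+\varepsilon+m\ge3m+\frac h4.
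\]
The actual price of quitting is $2A_{j+1}\ge4mA+2A$. It covers both the charge in the current round and the bound for all later rounds. This proves (ii).

\paragraph{The offline cost.}
Let $F_j(v)$ be the expected optimum of $G_j(v)$ divided by $T_j$. The offline evader can follow the survivor, whose label is uniform and independent of the copies. So for $|v|\le V$,
\[
F_{j+1}(v)\le\frac1{3m}+\Ex F_j(v+\xi),
\]
where $\xi$ is a symmetric random variable in $\{-1,0,1\}$. A walk of $L$ such steps from $0$ reaches $\pm(V+1)$ with probability at most $2e^{-V^2/(2L)}\le2/m$. Hence $F_L(0)\le L/(3m)+V+5=O(V)$.

The sequence $G_L(0)$ ends where it starts, so it can be repeated independently. This gives a lower bound of $\Omega(m/V)=\Omega(h^{3/2}/\log h)$ on the ratio. Each level has $h^{O(1)}$ possible placements of its copies, so at most $\exp(O(h\log^2h))$ points can occur. Take $h=\Theta(\log k/(\log\log k)^2)$, and add unused points to reach $k+1$.
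\end{proof}

\end{document}
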